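\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Eigenvalues of bounded degree trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05C50 (05C05, 11R80)}
\keywords{Tree eigenvalue, Totally real algebraic integer, Matching polynomial, Spectral measure}

\begin{abstract}
The eigenvalues of a finite tree of maximum degree at most $q+1$ are
algebraic integers whose conjugates all lie in $(-2\sqrt q,2\sqrt q)$.
For $q=1$ the converse is a theorem of Kronecker. We prove the converse
for every $q\geq2$. This gives the optimal degree in Salez's theorem that
totally real algebraic integers are tree eigenvalues. It also determines
the zeros of the matching polynomials of bounded degree graphs, for which
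the Heilmann--Lieb bound turns out to be the only restriction, and the
atoms of the spectral measure of percolation on a regular tree.
\end{abstract}
\maketitle

\section*{Introduction}

The eigenvalues of a finite graph are totally real algebraic integers.
Hoffman \cite{ho} conjectured that all such numbers occur, and this was
proved by Estes (\cite{es}, see also \cite{beg}). Salez \cite{sa1} then
showed that the graph can be taken to be a tree. As a consequence he
found the atoms of the limiting spectral measure of sparse
Erd\H{o}s--R\'enyi graphs, which answered a question of Ben Arous.

A bound on the degrees brings in a second condition. For an integer
$q\geq1$, let $\mathbb A_q$ be the set of algebraic integers whose
conjugates are all real and lie in $(-2\sqrt q,2\sqrt q)$. The eigenvalues
of a tree of maximum degree at most $q+1$ belong to $\mathbb A_q$. By
Kronecker's theorem \cite{kr}, the elements of $\mathbb A_1$ are the numbers
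$2\cos(k\pi/n)$ with $0<k<n$, so each of them is an eigenvalue of a path.

For $q\geq2$ there is no such list of the elements of $\mathbb A_q$, and one
can ask whether they all still occur. This is the bounded degree form of
the problems of Hoffman and Ben Arous. We believe that the question goes
back to Salez, although we cannot point to a printed statement. The
construction in \cite{sa1} does not answer it, because it clears
denominators by attaching many copies of a tree to a single vertex. Dong
and Zhang \cite{dz} and Dong \cite{do} give recursive criteria for the
related problem of prescribing the spectral radius and the maximum
degree. These criteria amount to a search with no bound on its length.
To our knowledge the set of eigenvalues had not been determined for any
$q\geq2$.

We show that the answer is positive for all $q$. Three sets are
determined in this way:
\begin{eqnarray*}
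\text{eigenvalues of trees of maximum degree}\leq q+1&=&\mathbb A_q\\
\text{matching zeros of graphs of maximum degree}\leq q+1&=&\mathbb A_q\\
\text{atoms for percolation on the $(q+1)$-regular tree}&=&\mathbb A_q
\end{eqnarray*}

Here a matching zero is a zero of the matching polynomial, so the second
line is a converse to the theorem of Heilmann and Lieb \cite{hl}. The atoms
in the third line are those of the expected spectral measure at the root,
for any percolation parameter in $(0,1)$. See \cite{bsv}, \cite{sa2},
\cite{bo} for this model.

The first line can also be read as a formula. Let $\lambda\neq0,\pm1$ be a
totally real algebraic integer, and let $H$ be the largest absolute value
of its conjugates. Then the least maximum degree of a tree with
eigenvalue $\lambda$ is
$$\left\lfloor H^2/4\right\rfloor+2.$$
In particular it does not depend on the degree of $\lambda$ over $\mathbb Q$.

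The proof is elementary. As in \cite{sa1} and \cite{dz}, we work with the
classical recursion which builds a rooted tree from its branches. The
main step is to show that the pairs of polynomials produced by this
recursion contain a translate of any finite pattern. We then evaluate at
$\lambda$ and add a long branching tail at the root. With
$\lambda=z+q/z$, each level of the tail acts as multiplication by $z$. For
$q=1$ this is the usual way of treating graphs with tails, as in
\cite{ms} or \cite[Lemma 3.1]{bb}. For $q\geq2$ we have $|z|>1$, and the
pattern expands until it fills an open subset of a number field. A
convexity argument finishes the proof. We obtain no useful bound on the
size of the tree, and we do not control the position of $\lambda$ in its
spectrum.

Section 1 sets up the recursion. In sections 2 and 3 we translate it into
a game with integer sequences, and we prove the result on patterns. Tails
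are added in section 4, and the main theorem is proved in section 5.
Section 6 deals with matching polynomials and spectral measures.

\section{Rooted trees and reachable pairs}

We fix an integer $q\geq2$ for the rest of the paper. Trees are finite,
except in section 6. The eigenvalues of a tree are those of its adjacency
matrix $A$.

A \emph{$q$-ary tree} is a rooted tree in which every vertex has at most
$q$ children. Its maximum degree is at most $q+1$. Conversely, a tree of
maximum degree at most $q+1$ becomes $q$-ary when it is rooted at a leaf.
We begin with the well-known necessary condition.

\begin{proposition}\label{necessary}
The eigenvalues of a $q$-ary tree belong to $\mathbb A_q$.
\end{proposition}

\begin{proof}
The tree is a subgraph of the complete $q$-ary tree with levels
$0,\ldots,n-1$, for some $n$. Let $\theta=\pi/(n+1)$. The function equal to
$q^{-k/2}\sin((k+1)\theta)$ on level $k$ is a positive eigenvector of the
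complete tree, with eigenvalue $2\sqrt q\cos\theta$. So our tree has
spectral radius less than $2\sqrt q$. Its characteristic polynomial is
monic with integer coefficients, so the conjugates of an eigenvalue are
eigenvalues too.
\end{proof}

We write the recursion for rooted trees in a form which needs no division.

\begin{definition}
Let $R$ be a commutative ring with a distinguished element $x$. The
\emph{reachable pairs} form the smallest subset of $R^2$ which contains all
pairs $(a,0)$ and is closed under the following rule: if
$(b,c_1),\ldots,(b,c_q)$ are reachable, then so is
$$(xb-c_1-\cdots-c_q,\ b).$$
\end{definition}

It follows by induction that reachable pairs remain reachable under
multiplication by an element of $R$, and under ring morphisms which
preserve the distinguished element.

\begin{proposition}\label{tree}
Let $(a,b)$ be reachable, with $b\neq0$. Then there are a $q$-ary tree with
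root $o$, and a function $f$ from its vertices to $R$, such that
$$f(o)=b,\qquad (x-A)f=a\,\delta_o.$$
\end{proposition}

\begin{proof}
We use induction on the number of applications of the rule. Since
$b\neq0$, we have $a=xb-\sum c_j$ with the pairs $(b,c_j)$ obtained earlier.
For each $j$ with $c_j\neq0$, take a tree and a function for $(b,c_j)$. Join
the roots of these trees to a new root $o$, and put $f(o)=b$. Then $(x-A)f$
equals $b-b=0$ at the old roots, and $xb-\sum c_j=a$ at $o$. It vanishes at
all other vertices.
\end{proof}

Thus $\lambda\in\mathbb R$ is an eigenvalue of a $q$-ary tree as soon as
$(0,1)$ is reachable for $R=\mathbb R$ and $x=\lambda$.

\section{Configurations}

In this section and the next one, $R$ is the polynomial ring $\mathbb Z[x]$.
Define rescaled Chebyshev polynomials by
$$V_{-1}=0,\qquad V_0=1,\qquad xV_n=V_{n+1}+qV_{n-1}\quad(n\geq0).$$
For $m\in\mathbb Z$ we put
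$$F_m=V_{|m|-2}+V_{|m|-4}+\cdots,$$
where the sum runs over the nonnegative indices. Thus $F_{-m}=F_m$ and
$F_0=F_1=0$. For $m\geq2$ the polynomial $F_m$ is monic of degree $m-2$, and
has the parity of $m$.

Let $\varepsilon_m$ be $1$ for $m$ odd and $0$ for $m$ even. Summing the
recurrence for $V_n$ gives
\begin{equation}\label{rec}
xF_m=F_{|m|+1}+qF_{|m|-1}-\varepsilon_m\qquad(m\in\mathbb Z).
\end{equation}
The term $\varepsilon_m$ appears because, for $m$ odd, the summation does not
produce the last term $V_0$ of $F_{|m|+1}$.

\begin{definition}
A \emph{configuration of order $N\geq0$} is a function
$\nu:\mathbb Z\to\mathbb Z$ supported on the \emph{sites} $-N,-N+2,\ldots,N$, with
$\sum_m\nu(m)=0$. We associate to it the polynomials
$$a_\nu=\sum_m\nu(m)F_{m+1},\qquad b_\nu=\sum_m\nu(m)F_m.$$
\end{definition}

Assume that $\nu$ is nonnegative on the negative sites. A \emph{splitting}
of $\nu$ is a decomposition of its restriction to the negative sites as a
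sum $\kappa^1+\cdots+\kappa^q$ of nonnegative integer functions. For each part
$\kappa=\kappa^j$, we keep $\kappa$ in place and reflect the remainder through $0$:
$$\tilde\nu(m)=\begin{cases}
\kappa(m)&\text{if }m<0,\\
\nu(0)&\text{if }m=0,\\
\nu(m)+\nu(-m)-\kappa(-m)&\text{if }m>0.
\end{cases}$$
We then shift one step to the left, by putting $\nu'(m)=\tilde\nu(m+1)$. The
$q$ functions $\nu'$ obtained in this way are the \emph{children} of the
splitting. If $N\geq1$ and $\nu(-N)=0$, they are configurations of order $N-1$.

\begin{lemma}\label{children}
Let $\nu_1,\ldots,\nu_q$ be the children of a splitting of $\nu$. Then
$$a_{\nu_j}=b_\nu\quad\text{for all }j,\qquad
a_\nu=xb_\nu-b_{\nu_1}-\cdots-b_{\nu_q}.$$
In particular, if all pairs $(a_{\nu_j},b_{\nu_j})$ are reachable, then so is
$(a_\nu,b_\nu)$.
\end{lemma}

\begin{proof}
We have $a_{\nu_j}=\sum\tilde\nu_j(m)F_m$. This equals $b_\nu$, because
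$F_{-m}=F_m$.

Next, we have $b_{\nu_j}=\sum\tilde\nu_j(m)F_{m-1}$. Each unit of $\nu$ at a
negative site $m$ is kept in one child and reflected in the other $q-1$.
Since $F_{-m-1}=F_{m+1}$, we get
$$\sum_jb_{\nu_j}=\sum_{m\geq0}\nu(m)\,qF_{m-1}
+\sum_{m<0}\nu(m)\bigl(F_{m-1}+(q-1)F_{m+1}\bigr).$$
By \eqref{rec}, the coefficient of $\nu(m)$ is $xF_m-F_{m+1}+\varepsilon_m$ in
both sums. Now $\varepsilon_m$ is constant on the sites and $\sum\nu(m)=0$, so
the total is $xb_\nu-a_\nu$.
\end{proof}

For example, let $q=2$ and $\nu=3\delta_{-1}-\delta_1-\delta_3-\delta_5$. Then
$-a_\nu=x^4-4x^2+3$ and $-b_\nu=x^3-2x$. The splitting $3=2+1$ has children
$$2\delta_{-2}-\delta_2-\delta_4,\qquad\delta_{-2}+\delta_0-\delta_2-\delta_4,$$
and the lemma becomes
$$x^4-4x^2+3=x(x^3-2x)-(x^2-2)-(x^2-1).$$

Two splittings will be used repeatedly. In the \emph{trivial} splitting,
all parts but one are zero. The \emph{balanced} splitting is given by
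$$\kappa^j(m)=\left\lfloor\frac{\nu(m)+j-1}{q}\right\rfloor.$$
Here $\kappa^j(m)$ lies between $\lfloor\nu(m)/q\rfloor$ and
$\lceil\nu(m)/q\rceil$. Moreover, both $\kappa^j(m)$ and $\nu(m)-\kappa^j(m)$ are
nondecreasing functions of the value $\nu(m)$.

\section{Admissible configurations}

We now describe a family of configurations in which splitting can be
continued until $b_\nu=0$. The conditions that mention $q=2$ serve only to
control rounding for small values, and can be ignored when $q\geq3$.

\begin{definition}
A configuration $\nu$ of order $N$ is \emph{admissible} if it has one of the
following four types.

\medskip
\emph{Odd type.} Here $N=2n-1$. The numbers $\mu_i=\nu(1-2i)$ and
$\sigma_i=\nu(2i-1)$ satisfy
$$\mu_1\geq\cdots\geq\mu_n\geq0,\qquad\sigma_1\geq\cdots\geq\sigma_n=-1,$$
together with the following conditions.
\begin{itemize}
\item[(O1)] If $q=2$ and $\mu_1\leq1$, then $\sigma_1\leq2$.
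\item[(O2)] If $q=2$ and $\sigma_1=-1$, then $\mu_2\leq1$ and $\mu_1\neq5$.
\end{itemize}

\medskip
\emph{Even type.} Here $N=2n\geq2$. The numbers $\mu_i=\nu(-2i)$ and
$\sigma_i=\nu(2i)$ satisfy
$$\mu_1\geq\cdots\geq\mu_n\geq0,\qquad
\sigma_0\geq\sigma_1\geq\cdots\geq\sigma_n=-1,$$
together with the following conditions.
\begin{itemize}
\item[(E1)] $\sigma_0\geq\lceil\mu_1/q\rceil$.
\item[(E2)] If $q=2$ and $\mu_1\leq1$, then $\sigma_0\neq5$.
\end{itemize}

\medskip
\emph{Block type.} Here $\nu=1_I-1_J$, where $I$ and $J$ are sets of
$\ell\geq1$ consecutive sites, $\max J=N$, and $I$ is contained in $[-N,-1]$ or
in $[0,N]$. The sets $I$ and $J$ may overlap.

\medskip
\emph{Double type.} Here $q=2$ and $\nu=2\delta_m-\delta_{N-2}-\delta_N$, where
$m$ is a site with $|m|\leq N-2$.
\end{definition}

For the block type, $J$ contains no negative site, since $I$ or $-I$
already consists of $\ell$ nonnegative sites. So all admissible
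configurations are nonnegative on the negative sites.

\begin{lemma}\label{closed}
Let $\nu$ be admissible of order $N$, with $b_\nu\neq0$. Then $\nu(-N)=0$, and
$\nu$ has a splitting whose children are all admissible of order $N-1$.
\end{lemma}

\begin{proof}
We treat the four types in turn.

\medskip
\emph{Block type.} Use the trivial splitting. Suppose first that
$I\subset[-N,-1]$. If $-N\in I$, then $I=-J$ and $b_\nu=0$, which is excluded.
So $\nu(-N)=0$. The children have block type, with $J$ replaced by $J-1$, and
$I$ replaced by $I-1$ or by $-I-1$.

Suppose now that $I\subset[0,N]$. All children are then equal to the shift
of $\nu$, which has block type if $0\notin I$. If $0\in I$, write $N=2n$. Since
$\nu\neq0$, we have $n\geq\ell$. The shift is given by
$$\mu=(1,0,\ldots,0),\qquad\sigma_i=1_{i<\ell}-1_{i>n-\ell}\quad(1\leq i\leq n),$$
and it has odd type.

\medskip
\emph{Double type.} If $m=N-2$, then $\nu=\delta_{N-2}-\delta_N$ has block type.
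If $m=2-N<0$, we use the splitting $2=1+1$. Both children are then
$\delta_{1-N}-\delta_{N-1}$, of block type. Otherwise $|m|\leq N-4$. The children
of the trivial splitting then have double type, with $m$ replaced by
$m-1$ or $-m-1$.

\medskip
\emph{Even type.} If $\mu_n\geq1$, then $\sigma_0\geq1$ by (E1), and the sum of
$\nu$ is at least $n+1-n$. This is impossible, so $\mu_n=0$.

Use the balanced splitting, and write $\kappa_i=\kappa(-2i)$ for one of its
parts. The corresponding child has order $2n-1$, and is given by
$$\mu'=(\sigma_0,\kappa_1,\ldots,\kappa_{n-1}),\qquad
\sigma'_i=\sigma_i+\mu_i-\kappa_i\quad(1\leq i\leq n).$$
The sequence $\mu'$ is nonnegative and nonincreasing, since
$\kappa_1\leq\lceil\mu_1/q\rceil\leq\sigma_0$. The sequence $\sigma'$ is
nonincreasing, and $\sigma'_n=-1$.

It remains to check (O1) and (O2) when $q=2$. If $\mu'_1=\sigma_0\leq1$, then
$\mu_1\leq2$ by (E1). So $\mu_1-\kappa_1\leq1$ and $\sigma'_1\leq\sigma_0+1\leq2$. If
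$\sigma'_1=-1$, then $\kappa_1=\mu_1$, which forces $\mu_1\leq1$. So $\mu'_2\leq1$,
and $\mu'_1=\sigma_0\neq5$ by (E2). Thus the child has odd type.

\medskip
\emph{Odd type.} If $\mu_n\geq1$, then $\sum\mu_i\geq n$ and $\sum\sigma_i\geq-n$.
Both must be equalities, so $\mu_i=1$ and $\sigma_i=-1$ for all $i$. This gives
$b_\nu=0$, which is excluded. Hence $\mu_n=0$. It follows that $n\geq2$,
because for $n=1$ we would have $\mu_1=-\sigma_1=1$.

For a part $\kappa$ of a splitting, write $\kappa_i=\kappa(1-2i)$. The child has
order $2n-2$, and is given by
$$\mu'=(\kappa_1,\ldots,\kappa_{n-1}),\qquad
\sigma'_{i-1}=\sigma_i+\mu_i-\kappa_i\quad(1\leq i\leq n).$$
In each splitting below, the sequences $\kappa$ and $\mu-\kappa$ are
nonincreasing. So $\mu'$ and $\sigma'$ are nonincreasing, and
$\sigma'_{n-1}=-1$. We put
$$k=\mu'_1=\kappa_1,\qquad\tau=\sigma'_0=\sigma_1+\mu_1-k.$$
The child has even type if $\tau\geq\lceil k/q\rceil$, unless $q=2$, $k\leq1$ and
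$\tau=5$. If $\tau=0$ and $k=1$, then $\mu'$ has values in $\{0,1\}$ and $\sigma'$
has values in $\{0,-1\}$, so the child has block type.

\smallskip
\emph{Case 1: $q=2$ and $(\mu_1,\sigma_1)=(3,-1)$.} We have $\mu_2\leq1$ by
(O2). Use the splitting
$$\mu=(2,0,\ldots,0)+(1,\mu_2,\ldots,\mu_n).$$
The second child has $(k,\tau)=(1,1)$, so it has even type. The first child
has $\mu'=(2,0,\ldots,0)$ and $\tau=0$. So $\sigma'$ consists of at least one
zero, followed by two entries $-1$. This child has double type, with $m=-2$.

\smallskip
\emph{Case 2: $q=2$ and $(\mu_1,\sigma_1)$ is $(2,4)$ or $(3,3)$.} Use the
trivial splitting. Then $(k,\tau)$ is $(2,4)$, $(3,3)$ or $(0,6)$, so both
children have even type.

\smallskip
\emph{Case 3: all other situations.} Use the balanced splitting.

Suppose first that $k\geq2$. Since $k\leq\lceil\mu_1/q\rceil$, we have
$$\mu_1\geq q(k-1)+1\geq2k-1,$$
and $\mu_1=2k-1$ is possible only if $q=2$. If $\sigma_1\geq0$ or $\mu_1\geq2k$,
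then $\tau\geq k-1\geq\lceil k/2\rceil$. Otherwise $\sigma_1=-1$, $\mu_1=2k-1$ and
$q=2$. Here $\mu_1\neq3$ because we are not in Case 1, and $\mu_1\neq5$ by
(O2). So $k\geq4$, and $\tau=k-2\geq\lceil k/2\rceil$. Either way the child has
even type.

Suppose now that $k\leq1$. We claim that $\tau\geq0$. This is clear if
$\sigma_1\geq0$. If $\sigma_1=-1$, then $\sum\mu_i=n$ and $\mu_n=0$, so $\mu_1\geq2$,
and the claim holds again.

If $\tau=0$, then $\sigma'$ has negative sum. So $k=1$, and the child has block
type. If $\tau\geq1$, the child has even type, provided that $\tau\neq5$ when
$q=2$. To check this, let $q=2$. If $\mu_1\leq1$, then $\tau\leq3$ by (O1). If
$\mu_1\geq2$, then $k=1$ and $\mu_1\in\{2,3\}$. The equality $\tau=5$ would then
give $\mu_1+\sigma_1=6$, which is Case 2.
\end{proof}

\begin{theorem}\label{admissible}
If $\nu$ is admissible, then $(a_\nu,b_\nu)$ is reachable.
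\end{theorem}

\begin{proof}
This holds by definition if $b_\nu=0$, and in particular in order $0$. The
general case follows by induction on the order, from Lemmas \ref{children}
and \ref{closed}.
\end{proof}

The odd type is defined by inequalities which leave a lot of room. This
gives the result on patterns.

\begin{theorem}\label{pattern}
Let $W$ be a finite subset of $\mathbb Z[x^2]\times x\mathbb Z[x^2]$. Then there
is $w_0\in\mathbb Z[x^2]\times x\mathbb Z[x^2]$ such that $w_0+w$ is reachable for
every $w\in W$.
\end{theorem}

\begin{proof}
For any configuration $\nu$ of odd order, with $\mu_i=\nu(1-2i)$ and
$\sigma_i=\nu(2i-1)$, we have
$$a_\nu=\sum_{i\geq1}(\sigma_i+\mu_{i+1})F_{2i},\qquad
b_\nu=\sum_{i\geq2}(\sigma_i+\mu_i)F_{2i-1}.$$
The polynomials $F_2,F_4,\ldots$ form a basis of $\mathbb Z[x^2]$, and
$F_3,F_5,\ldots$ form a basis of $x\mathbb Z[x^2]$. Given $w\in W$, we can
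therefore solve $(a_\nu,b_\nu)=w$ for finitely supported integer sequences
$(\sigma_i)_{i\geq1}$ and $(\mu_i)_{i\geq2}$, working downwards from large $i$.
The number $\mu_1$ does not appear in these equations, and we choose it to
make the total sum zero. Call the resulting configuration $\omega_w$.

Choose integers $r,h\geq1$ such that each $\omega_w$ is supported in
$[1-2r,2r-1]$ and has values in $[-h,h]$. Let $n=r+3hr(r+1)$, and define a
configuration $\nu_0$ of order $2n-1$ by
$$\mu_i=\sigma_i=3h(r+1-i)\quad(i\leq r),\qquad
\mu_i=0,\quad\sigma_i=-1\quad(r<i\leq n).$$
For $\nu_0+\omega_w$ both sequences are nonincreasing, and they start with a
value at least $2$. So $\nu_0+\omega_w$ has odd type, and Theorem
\ref{admissible} gives the result with $w_0=(a_{\nu_0},b_{\nu_0})$.
\end{proof}

\section{Trees with tails}

Fix $\lambda\in\mathbb A_q$ with $\lambda>0$. Let
$\lambda=\lambda_1,\lambda_2,\ldots,\lambda_d$ be the positive square roots of the
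conjugates of $\lambda^2$. They all lie in $(0,2\sqrt q)$. From now on we work
in the ring $R=\mathbb R^d$, with coordinatewise operations, and with
$$x=(\lambda_1,\ldots,\lambda_d).$$
Consider the following subsets of $\mathbb R^d$:
$$O_0=\mathbb Z[x^2],\qquad O_1=xO_0,\qquad K_0=\mathbb Q[x^2],\qquad K_1=xK_0.$$

Since $\lambda^2$ is an algebraic integer of degree $d$, both $O_0$ and $O_1$
are lattices in $\mathbb R^d$, and $K_1$ is dense. Since $K_0$ is a field, each
nonzero element of $K_1$ is invertible, with inverse in $K_1$. We read the
index of $O_k$ modulo $2$, so that $xO_k\subset O_{k+1}$, and we put
$$\Lambda_k=O_k\times O_{k+1}.$$

Joining $q$ copies of a tree to a new root adds one level to its tail. On
pairs this is the invertible linear map
$$M(b,c)=(xb-qc,\ b).$$
Write $\lambda_j=z_j+\bar z_j$ with $|z_j|=\sqrt q$. The number $z_j$ is not real,
so
$$(a,b)\mapsto(a_j-\bar z_jb_j)_{1\leq j\leq d}$$
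is a linear isomorphism from $R^2$ to $\mathbb C^d$. In these coordinates $M$ is
multiplication by $(z_1,\ldots,z_d)$, because
$$\lambda_jb_j-qc_j-\bar z_jb_j=z_j(b_j-\bar z_jc_j).$$
We use the norm $\|(a,b)\|=\max_j|a_j-\bar z_jb_j|$, which satisfies
$\|Mv\|=\sqrt q\,\|v\|$.

\begin{lemma}\label{growth}
There is $v_0\in\Lambda_0$ such that, for each $k\geq0$, all $v\in\Lambda_k$ with
$$\|v-M^kv_0\|\leq q^{k/2}$$
are reachable.
\end{lemma}

\begin{proof}
There is a constant $C$ such that each $y\in O_k$ can be written as
$$y=c_1+\cdots+c_q,\qquad c_j\in O_k,\qquad\|(0,c_j-y/q)\|\leq C.$$
Indeed, it suffices to fix bases of $O_0$ and $O_1$, and to divide each
coordinate of $y$ into $q$ integers which differ by at most $1$. Define
$\rho>0$ by $\rho=\sqrt q\,(\rho-C)$. We prove the statement with the larger
radius $\rho+q^{k/2}$, by induction on $k$.

Only finitely many elements of $\Lambda_0$ have norm at most $\rho+1$. Lift them
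to pairs of polynomials, apply Theorem \ref{pattern}, and evaluate at $x$.
This gives a point $v_0$ for which the case $k=0$ holds.

Now let $v=(a,b)\in\Lambda_{k+1}$ satisfy
$\|v-M^{k+1}v_0\|\leq\rho+q^{(k+1)/2}$. The element $y=xb-a$ belongs to
$O_{k+1}$, and $M^{-1}v=(b,y/q)$. Therefore
$$\|(b,y/q)-M^kv_0\|\leq\rho-C+q^{k/2}.$$
Decompose $y=c_1+\cdots+c_q$ as above. The pairs $(b,c_j)$ belong to
$\Lambda_k$ and lie within $\rho+q^{k/2}$ of $M^kv_0$, so they are reachable.
Hence $v=(xb-\sum c_j,b)$ is reachable.
\end{proof}

We pass from pairs to ratios, by considering the set
$$S=\{g\in K_1\mid(1,g)\text{ is reachable}\}.$$

\begin{theorem}\label{open}
There is a nonempty open set $\Omega\subset\mathbb R^d$ such that
$\Omega\cap K_1\subset S$.
\end{theorem}

\begin{proof}
Choose an invertible $a_0\in\mathbb R^d$ close to the first component of $v_0$,
so that the open set
$$\Omega=\{g\in\mathbb R^d\mid\|(a_0,a_0g)-v_0\|<1\}$$
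is not empty. Let $g\in\Omega\cap K_1$, and choose an integer $n\geq1$ with
$ng\in O_1$.

By compactness of the torus, there is a sequence of even integers
$k\to\infty$ along which $(z_j/\sqrt q)^k\to1$ for all $j$. Along this
sequence we have $q^{-k/2}M^kv_0\to v_0$. Choose points $a_k$ of the lattice
$nO_0$ at bounded distance from $q^{k/2}a_0$. Then $(a_k,a_kg)\in\Lambda_k$, and
$$q^{-k/2}\,\|(a_k,a_kg)-M^kv_0\|\to\|(a_0,a_0g)-v_0\|<1.$$
For large $k$ in the sequence, $a_k$ is invertible, and $(a_k,a_kg)$ is
reachable by Lemma \ref{growth}. Multiplying by $a_k^{-1}$ gives $g\in S$.
\end{proof}

\section{Eigenvalues of trees}

We keep the notation of section 4. The set $\Omega$ may be very small, and we
have no control on its location. The next lemma makes up for this.

\begin{lemma}\label{dense}
The set $S$ is dense in $\mathbb R^d$.
\end{lemma}

\begin{proof}
Let $\hat S$ be the set $S$, with the point $\infty=(\infty,\ldots,\infty)$ added
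if $(0,1)$ is reachable. Let $X$ be the closure of $\hat S$ in
$(\mathbb R\cup\{\infty\})^d$. Then $Y=X\cap\mathbb R^d$ is the closure of $S$ in
$\mathbb R^d$. We have $0\in S$, and $\Omega\subset Y$ by Theorem \ref{open}.

For $s\in\mathbb R^d$, consider the coordinatewise M\"obius transformations
$$\Phi(g)=\frac1{x-qg},\qquad\Phi_s(g)=\frac1{x-(q-1)s-g}.$$
If $g,s\in S$, then the pairs $(x-qg,1)$ and $(x-(q-1)s-g,1)$ are reachable.
Their first entries lie in $K_1$, so each is zero or invertible. Also
$\Phi(\infty)=\Phi_s(\infty)=0$. Hence $\Phi$ and $\Phi_s$ map $\hat S$ into itself,
for $s\in S$. By continuity, $\Phi$ and $\Phi_s$ map $X$ into itself for all
$s\in Y$.

A transformation which is elliptic in every coordinate generates a
relatively compact subgroup of $PGL_2(\mathbb R)^d$, so its inverse is a limit
of positive powers. This applies to $\Phi$, since $\lambda_j^2<4q$. Thus
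$\Phi^{-1}$ maps $X$ into itself. In particular $Y$ contains
$$e=\Phi^{-2}(0)=x/q.$$
The map $\Phi_e(g)=1/(x/q-g)$ is also elliptic in every coordinate, since
$0<\lambda_j/q<2$. So $\Phi_e^{-1}$ maps $X$ into itself too. It follows that $Y$
is stable under the affine maps
\begin{eqnarray*}
\Phi^{-1}\Phi_e(g)&=&e+(g-e)/q\\
\Phi_e^{-1}\Phi(g)&=&e+q(g-e)\\
\Phi_e^{-1}\Phi_s(g)&=&g+(q-1)(s-e)\qquad(s\in Y).
\end{eqnarray*}

Let $\Gamma=Y-e$. This set is closed and contains $0$. The above formulae show
that $c+tc'\in\Gamma$ for all $c,c'\in\Gamma$ and all $t=n(q-1)q^{-k}$ with
integers $n,k\geq0$. These numbers $t$ are dense in $[0,\infty)$, so $\Gamma$ is a
closed convex cone. It has nonempty interior, because $\Omega\subset Y$.

Let $c\in\Gamma$ be invertible, and let $t>0$. We have
$\Phi(e+tc/q)=-1/(tc)$, so $-1/(tc)-e\in\Gamma$. Multiplying by $t$ and letting
$t\to0$, we obtain
\begin{equation}\label{inv}
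-1/c\in\Gamma.
\end{equation}

Now fix an index $j$, and let $u_j$ be the $j$-th standard basis vector.
Take an invertible $c$ in the interior of $\Gamma$. The $j$-th coordinates of
$c$ and $-1/c$ have opposite signs, so the open segment between these points
contains a point $p$ with $p_j=0$. By convexity $p$ is interior to $\Gamma$.
After a small perturbation, we may assume that its other coordinates are
nonzero. For small $t>0$, applying \eqref{inv} to $p\pm tu_j$ gives
$$-t/(p\pm tu_j)\in\Gamma.$$
As $t\to0$ this tends to $\mp u_j$. So $\Gamma$ contains $\pm u_j$ for all $j$,
and therefore $\Gamma=\mathbb R^d$.
\end{proof}

\begin{theorem}\label{field}
Let $\lambda\in\mathbb A_q$ be positive, and let $h\in\lambda\mathbb Q(\lambda^2)$. Then
there are a $q$-ary tree with root $o$, and a real function $f$ on its
vertices, such that
$$f(o)=1,\qquad(\lambda-A)f=h\,\delta_o.$$
\end{theorem}

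\begin{proof}
Let $\tilde h\in K_1$ have first coordinate $h$. By Lemma \ref{dense}, we can
choose $g_1\in S$ such that $g_2=x-\tilde h-g_1$ lies in $\Omega$. Since
$g_2\in K_1$, Theorem \ref{open} gives $g_2\in S$. We apply the rule to
$(1,g_1)$, $(1,g_2)$ and $q-2$ copies of $(1,0)$, and find that $(\tilde h,1)$ is
reachable. Projecting to the first coordinate, we can conclude by
Proposition \ref{tree}.
\end{proof}

Our main result is the case $h=0$.

\begin{theorem}\label{main}
A number is an eigenvalue of a finite tree of maximum degree at most
$q+1$ if and only if it is an algebraic integer whose conjugates all lie
in the real interval $(-2\sqrt q,2\sqrt q)$.
\end{theorem}

\begin{proof}
The condition is necessary by Proposition \ref{necessary}. Conversely, let
$\lambda\in\mathbb A_q$. If $\lambda>0$, apply Theorem \ref{field} with $h=0$. The
case $\lambda<0$ follows, because the spectrum of a tree is symmetric. For
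$\lambda=0$, take the tree with one vertex.
\end{proof}

Together with Kronecker's theorem for $q=1$, this proves the formula
$\lfloor H^2/4\rfloor+2$ from the introduction. Several eigenvalues can also be
prescribed at the same time, with multiplicities.

\begin{theorem}
A monic polynomial $P\in\mathbb Z[x]$ divides the characteristic polynomial of
a tree of maximum degree at most $q+1$ if and only if all its roots lie in
$(-2\sqrt q,2\sqrt q)$.
\end{theorem}

\begin{proof}
Only the sufficiency needs a proof. Write $P=P_1\cdots P_r$, with $P_i$ monic
and irreducible. By Theorem \ref{main}, $P_i$ divides the characteristic
polynomial of a $q$-ary tree $T_i$. Take a path $p_1,\ldots,p_r$, attach a new
vertex $p'_i$ to each $p_i$, and join $p'_i$ to the roots of two copies of $T_i$.
The resulting tree has maximum degree at most $q+1$, since $q+1\geq3$.

Consider the functions which are supported on the two copies of $T_i$ and
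take opposite values on them. They form an invariant subspace, on which
$A$ acts as the adjacency matrix of $T_i$. These $r$ subspaces are
orthogonal, and the result follows.
\end{proof}

\section{Matching polynomials and spectral measures}

The matching polynomial of a graph with $n$ vertices is
$\sum_k(-1)^km_kx^{n-2k}$, where $m_k$ is the number of matchings with $k$
edges. Heilmann and Lieb \cite{hl} proved that its zeros are real, and that
they lie in $(-2\sqrt q,2\sqrt q)$ when the maximum degree is at most $q+1$.

\begin{theorem}
The zeros of the matching polynomials of the graphs of maximum degree at
most $q+1$ are exactly the elements of $\mathbb A_q$.
\end{theorem}

\begin{proof}
The matching polynomial is monic with integer coefficients, so its zeros
belong to $\mathbb A_q$ by the theorem of Heilmann and Lieb. For a tree it
coincides with the characteristic polynomial (see \cite{go}). So all elements
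of $\mathbb A_q$ occur, by Theorem \ref{main}.
\end{proof}

Now let $(T,o)$ be a random rooted tree of bounded degree, possibly
infinite. For a vertex $v$, let $\mu_{T,v}$ be the spectral measure of the
adjacency operator at $\delta_v$. The expected spectral measure is
$\mathbb E\,\mu_{T,o}$.

We use the following result of Salez \cite[Theorem 2]{sa2}. Assume that
$(T,o)$ is unimodular, and fix $\lambda\in\mathbb R$. Then almost surely the
vertices $v$ with $\mu_{T,v}(\{\lambda\})>0$ induce a forest whose components are
finite and have $\lambda$ as an eigenvalue.

\begin{theorem}
Let $(T,o)$ be the cluster of a fixed vertex in Bernoulli bond percolation
on the $(q+1)$-regular tree, with parameter in $(0,1)$. Then the set of atoms
of $\mathbb E\,\mu_{T,o}$ is $\mathbb A_q$. The same holds for any unimodular
Galton--Watson tree whose degree distribution has support
$\{0,1,\ldots,q+1\}$.
\end{theorem}

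\begin{proof}
In both cases $(T,o)$ is unimodular, with degrees at most $q+1$. If $\lambda$ is
an atom, then by Salez's result it is an eigenvalue of a finite subtree.
So $\lambda\in\mathbb A_q$, by Proposition \ref{necessary}.

Conversely, let $\lambda\in\mathbb A_q$. Take a tree given by Theorem \ref{main}, and
root it at a vertex where some eigenvector for $\lambda$ does not vanish. With
positive probability $(T,o)$ is isomorphic to this rooted tree, and on that
event $\mu_{T,o}(\{\lambda\})>0$.
\end{proof}

\end{document}
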